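\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sech}{sech}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Sharp Myers-type theorems under Ricci pinching]{The Einstein tensor and sharp Myers-type theorems on Ricci pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we show that a pointwise pinching condition on the Ricci tensor alone forces compactness in every dimension. A complete Riemannian manifold of dimension $n\geq 4$ is compact if, outside a compact set, $R>0$ and $|Rc|^2\leq\sigma R^2$ for a constant $\sigma<\frac{1}{n-1}$. This constant is optimal for every $n$. The manifold is also compact if $Rc\geq\epsilon Rg>0$ outside a compact set and $\epsilon$ exceeds an explicit number $\epsilon_n<\frac1n$, which answers the question of Hamilton and Ni in this range. For $3\leq n\leq 10$ we obtain $\epsilon_n=\frac{1}{2(n-1)}$, the optimal value for pinching outside a compact set. Nothing is assumed about the Weyl tensor, the sectional curvature or the volume growth.
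\end{abstract}

\maketitle

\section{Introduction}

A complete manifold $(M^n,g)$, $n\geq3$, with $Rc=\frac1nRg>0$ is compact: the scalar curvature $R$ is constant by Schur's lemma, and then the theorem of Bonnet and Myers applies. It is natural to ask whether compactness survives when the eigenvalues of $Rc$ are only comparable at each point, that is, when
\begin{equation}\label{pinch}
Rc\geq\epsilon Rg>0
\end{equation}
for a constant $\epsilon>0$. This condition is scale invariant and gives no uniform positive lower bound for $Rc$. The question was raised by R.~Hamilton for $n=3$ (see \cite[Conjecture 3.39]{CLN}) and by L.~Ni \cite{N05} for general $n$. One may see \cite{N25} for a recent account.

The first results came from geometric flows. Let $W$, $V$, $U$ be the Weyl, traceless Ricci and scalar parts of the curvature tensor. B.-L.~Chen and X.-P.~Zhu \cite{CZ} used the Ricci flow to prove the compactness of complete manifolds of dimension $n\geq4$ with bounded positive scalar curvature and
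\begin{equation}\label{CZ}
|W|^2+|V|^2\leq\delta|U|^2,\qquad \delta<\delta_n,
\end{equation}
where $\delta_4=\frac15$, $\delta_5=\frac1{10}$ and $\delta_n=\frac{2}{(n-2)(n+1)}$ for $n\geq6$. Weaker pinching conditions on the full curvature tensor were treated by L.~Ni and B.~Wu \cite{NW} and by S.~Brendle and R.~Schoen \cite{BS}. Recently A.~Deruelle, M.-C.~Lee, F.~Schulze, M.~Simon and P.~Topping \cite{DLSST} proved that PIC1 pinched manifolds are flat or compact.

As for the condition (\ref{pinch}) itself, the case $n=3$ was settled by the work of J.~Lott \cite{Lott}, Deruelle, Schulze and Simon \cite{DSS}, and Lee and Topping \cite{LT}. Following H.-L.~Gu \cite{Gu}, L.~Ma and L.~Cheng \cite{MC} used the Yamabe flow to treat locally conformally flat manifolds with bounded curvature, and Cheng \cite{Cheng} later removed the curvature bound. For K\"ahler manifolds there are the results of G.~Liu and Ni \cite{LN} and of H.~Yin \cite{Yin}, and the general theorem of Y.~Deng and R.~Ji \cite{DJ}.

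When $n\geq4$, each of these results needs either a K\"ahler structure or information on the whole curvature tensor. As far as we know, it was not known for any $n\geq4$ and any $\epsilon<\frac1n$ that (\ref{pinch}) by itself implies compactness. In this paper, we prove two Myers-type theorems whose hypotheses involve only the Ricci tensor. All manifolds are smooth, connected and without boundary.

\begin{thm}\label{main1}
Let $(M^n,g)$, $n\geq4$, be a complete Riemannian manifold. Suppose that outside a compact set $R>0$ and
$$
|Rc|^2\leq\sigma R^2,
$$
where $\sigma<\frac1{n-1}$ is a constant. Then $M^n$ is compact.
\end{thm}

The cylinder $S^{n-1}\times\mathbb{R}$ has $|Rc|^2=\frac1{n-1}R^2$. So the constant is optimal in every dimension, even if the pinching is required everywhere. In the notation of (\ref{CZ}), the hypothesis reads
$$
|V|^2\leq\delta|U|^2,\qquad\delta<\frac{2}{n-2}.
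$$
Thus both the Weyl term and the curvature bound can be deleted from the compactness theorem of Chen and Zhu, and the best constant in it is $\frac2{n-2}$.

\begin{thm}\label{main2}
Let $(M^n,g)$, $n\geq3$, be a complete Riemannian manifold, and put
$$
\epsilon_n=\frac1{2(n-1)}\quad\text{if } n\leq10,\qquad
\epsilon_n=\frac1{n+2+2\sqrt{n-1}}\quad\text{if } n\geq10.
$$
Suppose that $Rc\geq\epsilon Rg>0$ outside a compact set, where $\epsilon>\epsilon_n$ is a constant. Then $M^n$ is compact.
\end{thm}

For $n\leq10$ the hypothesis says that the Schouten tensor is positive and pinched. In these dimensions Theorem \ref{main2} becomes false if $\epsilon_n$ is replaced by any smaller number (see Remark \ref{ex2}). We also obtain the alternative asked for in \cite[Problem 1.3]{N25}, in the same ranges of constants.

\begin{thm}\label{main3}
In Theorem \ref{main1} or Theorem \ref{main2}, denote the compact set by $K$ and replace $R>0$ by $R\geq0$. Then $Rc\equiv0$ on every unbounded component of $M\setminus K$. In particular, if $K$ is empty, then $M^n$ is compact or Ricci flat.
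\end{thm}

\begin{rem}
The examples in Remark \ref{ex2} are pinched only outside a compact set. We do not claim that $\epsilon_n$ is optimal when (\ref{pinch}) is required on all of $M$, and we do not know whether Theorem \ref{main2} is optimal for $n\geq11$.
\end{rem}

The proofs use no flow. Under our hypotheses the Einstein tensor $E=\frac12Rg-Rc$ is positive and divergence free, so the operator $\langle E,\nabla^2\,\cdot\,\rangle$ is elliptic and in divergence form, as in the work of S.-Y.~Cheng and S.-T.~Yau \cite{CY}. If $M$ is noncompact, we construct in Section 3 a positive supersolution $u$ near infinity by solving a fully nonlinear extremal equation. The flux of $E(\nabla u)$ through the level sets of $u$ forces
$$
\int\frac{Rc(\nabla u,\nabla u)}{u}=\infty .
$$
In Section 4 we prove a weighted Bochner inequality which shows that the same integral is finite. The constants in Theorems \ref{main1} and \ref{main2} come from the algebra behind these two steps.

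Several ingredients have earlier sources. The pairing of the contracted Bianchi identity with the Bochner formula is the idea of the almost-Schur lemma of C.~De Lellis and Topping \cite{DT} on closed manifolds. We solve the extremal equation by the method of H.~O.~Cordes \cite{Cordes}, which I.~Smears and E.~S\"uli \cite{SS} applied to Bellman equations on convex domains. The weighted identity is of the kind used by B.~Gidas and J.~Spruck \cite{GS}. Potential theory was applied to Ricci pinched three-manifolds in \cite{BMOP}, and a different Bellman equation appears in the K\"ahler setting in \cite{Yin}.

\section{Preliminaries}

We identify symmetric $2$-tensors with symmetric matrices by means of orthonormal bases, and we use the Hilbert--Schmidt inner product. The traceless part of $S$ is $S^\circ=S-\frac1n(\tr S)I$. By the Cauchy--Schwarz inequality, every eigenvalue $\lambda$ of $S^\circ$ satisfies
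\begin{equation}\label{eig}
\lambda^2\leq\frac{n-1}{n}|S^\circ|^2 .
\end{equation}
Integrals are taken with respect to the Riemannian measure, and over $M$ unless a domain is indicated. The tensor $E=\frac12Rg-Rc$ satisfies
$$
\dv E=0,\qquad \tr E=\frac{n-2}{2}R .
$$
We use the Bochner formula in the form
\begin{equation}\label{bochner}
\dv(\nabla_{\nabla v}\nabla v-\Delta v\,\nabla v)=|\nabla^2v|^2-(\Delta v)^2+Rc(\nabla v,\nabla v).
\end{equation}

The following definition lets us treat both pinching conditions together.

\begin{defn}\label{pinchingset}
Let $n\geq3$. A \emph{pinching set} is a nonempty compact set $\cP$ of positive definite symmetric $n\times n$ matrices of trace one, invariant under conjugation by $O(n)$, such that
\begin{equation}\label{cordes}
|\rho^\circ|^2<\frac{(n-2)^2}{4n(n-1)}\qquad\text{for all }\rho\in\cP .
\end{equation}
A metric is \emph{$\cP$-pinched} on a set $\Omega$ if at each point of $\Omega$ we have $Rc=R\rho$ for some $\rho\in\cP$.
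\end{defn}

To a pinching set we attach the extremal operator
\begin{equation}\label{F}
F(S)=\frac{2n}{n-2}\max_{\rho\in\cP}\Big\langle\frac12I-\rho,S\Big\rangle=\tr S+N(S),
\end{equation}
where
$$
N(S)=\frac{2n}{n-2}\max_{\rho\in\cP}\langle-\rho^\circ,S\rangle .
$$
Both $F$ and $N$ are $O(n)$-invariant and positively homogeneous of degree one. The average of $\rho^\circ$ over an $O(n)$-orbit is zero. Hence, with $\kappa=\frac{2n}{n-2}\max_{\cP}|\rho^\circ|$, we have
\begin{equation}\label{N}
N(S)\geq0,\qquad |N(S_1)-N(S_2)|\leq\kappa|S_1^\circ-S_2^\circ| .
\end{equation}
The inequality (\ref{cordes}) is the Cordes condition
\begin{equation}\label{theta}
\theta:=\kappa\sqrt{\frac{n-1}{n}}<1 .
\end{equation}
By (\ref{eig}), every $\rho\in\cP$ satisfies
$$
\frac12I-\rho=\frac{n-2}{2n}\Big(I-\frac{2n}{n-2}\rho^\circ\Big)\geq\frac{n-2}{2n}(1-\theta)I .
$$
Moreover, the matrices in $\cP$ are uniformly positive definite. So there are constants $a,A>0$, depending only on $\cP$, such that at each point where $g$ is $\cP$-pinched and $R\geq0$ we have
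\begin{equation}\label{E1}
aRg\leq E\leq A\,Rc .
\end{equation}
At such a point (\ref{F}) also gives
\begin{equation}\label{E2}
\langle E,S\rangle\leq\frac{n-2}{2n}R\,F(S)\qquad\text{for every symmetric }S .
\end{equation}

We first show that the scalar curvature of a pinched metric has a unique continuation property. Closely related sign rigidity theorems, also based on the Einstein tensor, were proved by M.~Gao, Y.~Liu and G.~Zhang \cite{GLZ}.

\begin{lem}\label{unique}
Let $g$ be $\cP$-pinched with $R\geq0$ on a connected open set $\Omega$. Then either $Rc\equiv0$ on $\Omega$, or $R>0$ almost everywhere on $\Omega$.
\end{lem}

\begin{proof}
Let $x\in\Omega$ and let $r$ be the distance from $x$. Choose $r_0>0$ below the injectivity radius at $x$ such that $B(x,r_0)\subset\Omega$ and $\nabla^2(r^2/2)\leq2g$ on this ball. This can be done locally uniformly in $x$. Put $m_x(t)=\int_{B(x,t)}R$. For $0<t<r_0$, by (\ref{E1}) and $\dv E=0$,
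\begin{align*}
a\,t\,m_x'(t)&\leq\int_{\partial B(x,t)}E(r\nabla r,\nabla r)\\
&=\int_{B(x,t)}\langle E,\nabla^2(r^2/2)\rangle\leq(n-2)m_x(t).
\end{align*}
Thus $t^{-(n-2)/a}m_x(t)$ is nonincreasing. If $R$ vanishes to infinite order at $x$, it follows that $R=0$ on $B(x,r_0)$. The set of such points $x$ is therefore open and closed in $\Omega$. If it is all of $\Omega$, then $Rc=R\rho\equiv0$. Otherwise it is empty. A smooth function vanishes to infinite order at every Lebesgue density point of its zero set, so in this case the zero set of $R$ in $\Omega$ has measure zero.
\end{proof}

We shall argue by contradiction, under the following hypothesis.

\medskip
\noindent\textbf{(H)} \emph{$(M^n,g)$ is complete and noncompact, $K\subset M$ is a compact set with nonempty interior, $g$ is $\cP$-pinched on $M\setminus K$, and $R>0$ almost everywhere on $M\setminus K$.}
\medskip

Under (H) we have $R\geq0$ and $Rc\geq0$ on $M\setminus K$. Fix $\beta\in C_c^\infty(M)$ such that the tensor
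$$
Q=Rc+\beta^2g
$$
satisfies $Q\geq g$ on $K$. Then $Q\geq0$ on $M$. For $v\in W^{2,2}_{loc}(M)$ set
$$
\|v\|^2=\int\big(|\nabla^2v|^2+Q(\nabla v,\nabla v)\big).
$$
Let $D\supset K$ be a connected compact domain with smooth boundary, and let $v_K$ be the mean value of $v$ on $K$. Applying the Poincar\'e inequality on $D$ first to $|\nabla v|$ and then to $v$, we get
\begin{equation}\label{local}
\|v-v_K\|_{W^{2,2}(D)}\leq C_D\|v\| .
\end{equation}
Hence the functions with $\|v\|<\infty$, taken modulo constants, form a Hilbert space. We denote by $\cH$ the closure of $C_c^\infty(M)$ in this space. We write $v\in\cH$ for a function $v$ if its class belongs to $\cH$.

\begin{lem}\label{onto}
Assume \textup{(H)}, and put $Tv=\beta\nabla v$. Then $T:\cH\to L^2$ is compact, and
\begin{equation}\label{identity}
\|v\|^2=\|\Delta v\|_{L^2}^2+\|Tv\|_{L^2}^2\qquad\text{for all }v\in\cH .
\end{equation}
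Moreover, there is a bounded linear map $G:L^2(M)\to\cH$ such that $-\Delta Gf=f$ for all $f$.
\end{lem}

\begin{proof}
The compactness of $T$ follows from (\ref{local}) and Rellich's theorem. For $v\in C_c^\infty(M)$ we get (\ref{identity}) by integrating (\ref{bochner}), and it extends to $\cH$ by continuity. It remains to show that $\Delta:\cH\to L^2$ is onto, for then we may take $G$ to be the inverse of $-\Delta$ on $(\ker\Delta)^\perp$.

The range is closed. Otherwise there are $v_j\in(\ker\Delta)^\perp$ with $\|v_j\|=1$ and $\Delta v_j\to0$. Along a subsequence $Tv_j$ converges, so $v_j$ converges by (\ref{identity}). The limit is a unit vector lying in both $\ker\Delta$ and $(\ker\Delta)^\perp$, which is impossible.

Next we recall why $M$ has infinite volume. Let $\gamma$ be a unit speed ray, and choose $t_0$ with $K\subset B(\gamma(0),t_0)$. For $\ell>2$ put $y=\gamma(t_0+\ell)$. The ball $B(y,\ell)$ does not meet $K$, and $B(y,\ell)\setminus B(y,\ell-2)$ contains $B(\gamma(t_0+1),1)$. By the Bishop--Gromov inequality in $B(y,\ell)$,
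$$
\Vol B(\gamma(t_0+1),1)\leq\Big(1-\Big(1-\frac2\ell\Big)^n\Big)\Vol B(y,\ell).
$$
Letting $\ell\to\infty$ gives $\Vol M=\infty$.

Now let $f\in L^2$ be orthogonal to the range. Then $f$ is harmonic, so $\int\eta^2|\nabla f|^2\leq4\int|\nabla\eta|^2f^2$ for each compactly supported Lipschitz function $\eta$. By completeness $f$ is constant, and since the volume is infinite, $f=0$.
\end{proof}

\section{A potential for the Einstein tensor}

Throughout this section we assume (H). We first solve the extremal equation near infinity.

\begin{lem}\label{existence}
There are a nonconstant function $u\in\cH$ and a compact set $K_1\supset K$ such that, almost everywhere,
\begin{equation}\label{equation}
\Delta u\leq0\ \text{ on }M,\qquad F(\nabla^2u)=0\ \text{ on }M\setminus K_1 .
\end{equation}
\end{lem}

\begin{proof}
Since $Q\geq0$, the identity (\ref{identity}) gives
\begin{equation}\label{traceless}
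\|(\nabla^2v)^\circ\|_{L^2}^2\leq\frac{n-1}{n}\|\Delta v\|_{L^2}^2+\|Tv\|_{L^2}^2,\qquad v\in\cH .
\end{equation}
Fix $o\in M$. Let $\chi_j$ be the characteristic function of $M\setminus B(o,j)$, regarded as a multiplication operator on $L^2$. These operators are self-adjoint and tend strongly to zero. As $TG$ is compact, the operator norm of $TG\chi_j$, which equals that of $\chi_j(TG)^*$, tends to zero. By (\ref{theta}) we can fix $\chi=\chi_j$ such that
$$
\theta_1^2:=\theta^2+\kappa^2\|TG\chi\|_{op}^2<1 .
$$

Choose $\varphi\in C_c^\infty(M)$ with $\varphi\geq0$ and $\varphi\not\equiv0$, and define $\Phi:L^2\to L^2$ by
$$
\Phi(f)=N\big(\nabla^2G(\varphi+\chi f)\big).
$$
By (\ref{N}) and (\ref{traceless}), applied to $v=G\chi(f_1-f_2)$, we have
$$
\|\Phi(f_1)-\Phi(f_2)\|_{L^2}\leq\theta_1\|f_1-f_2\|_{L^2}.
$$
Let $f$ be the fixed point of $\Phi$ and put $u=G(\varphi+\chi f)$. Then
$$
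-\Delta u=\varphi+\chi N(\nabla^2u)\geq\varphi .
$$
So $u$ is superharmonic and nonconstant, and (\ref{equation}) holds with $K_1=K\cup\overline{B(o,j)}\cup\operatorname{supp}\varphi$.
\end{proof}

So far $u$ is determined only up to an additive constant, and we do not know that it is bounded below. The main point in the next proof is that the norm of $\cH$ contains the Ricci curvature, and therefore controls the Dirichlet form of $E$.

\begin{thm}\label{flux}
The additive constant in Lemma \ref{existence} can be chosen so that $u$ has a positive essential lower bound on every compact set and
\begin{equation}\label{infinite}
\int_{M\setminus K_1}\frac{Rc(\nabla u,\nabla u)}{u}=\infty .
\end{equation}
\end{thm}

\begin{proof}
All infima below are essential infima, and pointwise statements hold almost everywhere. A weakly superharmonic function is locally bounded below and satisfies the strong minimum principle \cite[Theorems 8.17--8.19]{GT}. Since $u$ is nonconstant, this means that
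\begin{equation}\label{minimum}
\inf_Du>\inf_Mu\geq-\infty
\end{equation}
for every compact set $D$ of positive measure.

\emph{Step 1: a flux inequality.} Choose real numbers $b_0,b_1$ with
$$
\inf_Mu<b_0<b_1<\inf_{K_1}u .
$$
Let $\zeta$ be a smooth function on $\mathbb{R}$ with $\zeta=1$ on $(-\infty,b_0]$, $\zeta=0$ on $[b_1,\infty)$ and $\zeta'<0$ on $(b_0,b_1)$. Both $\zeta(u)$ and $\zeta'(u)$ vanish on $K_1$. Put
$$
\omega=-\zeta'(u)E(\nabla u,\nabla u)\geq0 .
$$
The function $\zeta(u)\in W^{1,2}_{loc}$ takes each of the values $0$ and $1$ on a set of positive measure. So $\zeta'(u)\nabla u\neq0$ on a set of positive measure. By (H) and (\ref{E1}), $E$ is positive definite almost everywhere outside $K$. Hence $\omega>0$ on a set of positive measure.

The vector field $\zeta(u)E(\nabla u)$ is in $W^{1,1}_{loc}$. From $\dv E=0$, (\ref{E2}) and (\ref{equation}) we get
$$
\dv\big(\zeta(u)E(\nabla u)\big)=\zeta(u)\langle E,\nabla^2u\rangle-\omega\leq-\omega .
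$$
Therefore every compactly supported Lipschitz function $\psi\geq0$ satisfies
\begin{equation}\label{weak}
\int\psi\,\omega\leq\int\zeta(u)E(\nabla u,\nabla\psi).
\end{equation}
By (\ref{E1}), we also have
\begin{equation}\label{dominate}
0\leq\zeta(u)E\leq AQ\qquad\text{on }M .
\end{equation}

\emph{Step 2: the choice of the constant.} Take $u_j\in C_c^\infty(M)$ with $\|u_j-u\|\to0$. By (\ref{local}), after passing to a subsequence, there are constants $c_j$ with $u_j-c_j\to u$ almost everywhere. Taking $\psi=|u_j|$ in (\ref{weak}) and using (\ref{dominate}), we obtain
$$
\int|u_j|\,\omega\leq A\|u\|\,\|u_j\| .
$$
The right side is bounded. By Fatou's lemma, no subsequence of $|c_j|$ tends to infinity. So we may assume that $c_j$ converges. We add its limit to $u$, and we translate $b_0$, $b_1$ and $\zeta$ accordingly. This does not change $\zeta(u)$ or $\omega$, and now $u_j\to u$ almost everywhere.

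Let $\Psi\geq0$ be a continuous piecewise linear function on $\mathbb{R}$ with finitely many corners and $\Psi(0)=0$. Set $\Psi'=0$ at the corners. We claim that
\begin{equation}\label{weak2}
\int\Psi(u)\,\omega\leq\int\Psi'(u)\zeta(u)E(\nabla u,\nabla u).
\end{equation}
Indeed, (\ref{weak}) with $\psi=\Psi(u_j)$ and (\ref{dominate}) give
$$
\int\Psi(u_j)\,\omega\leq\int\Psi'(u_j)\zeta(u)E(\nabla u,\nabla u)+A\sup|\Psi'|\,\|u\|\,\|u_j-u\| .
$$
Since $\nabla u=0$ almost everywhere on each level set of $u$, we have $\Psi'(u_j)\to\Psi'(u)$ almost everywhere on $\{\nabla u\neq0\}$. So (\ref{weak2}) follows from Fatou's lemma on the left and dominated convergence on the right.

\emph{Step 3: positivity.} Take $\Psi(t)=\max\{-t,0\}$ in (\ref{weak2}). This gives
$$
\int_{\{u<0\}}\zeta(u)E(\nabla u,\nabla u)\leq0 .
$$
Put $b=\min\{0,b_1\}$. Then $\nabla u=0$ on $\{u<b\}$, so $\max\{b-u,0\}$ is constant. It vanishes on $K_1$, and hence $u\geq b$ on $M$. Since $\inf_Mu<b_1$, we must have $b=0$. Thus $u\geq0$ and $b_0>0$. The positive lower bounds on compact sets now follow from (\ref{minimum}).

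\emph{Step 4: divergence of the integral.} For $0<s<b_0$ take $\Psi(t)=\min\{|t|,s\}$ in (\ref{weak2}). Since $\omega=0$ on $\{u\leq b_0\}$, we get
$$
s\int\omega\leq\int_{\{u<s\}}E(\nabla u,\nabla u)\leq As\int_{\{u<s\}}\frac{Rc(\nabla u,\nabla u)}{u}.
$$
The sets $\{u<s\}$ lie in $M\setminus K_1$ and decrease to a null set as $s\to0$. If the integral in (\ref{infinite}) were finite, then dividing by $s$ and letting $s\to0$ would give $\int\omega=0$. This contradicts Step 1.
\end{proof}

\section{Pinching estimates}

In this section we bound the integral in (\ref{infinite}) from above. For $c>0$, a symmetric matrix $S$ and a vector $X\in\mathbb{R}^n$, define
$$
J_c(S,X)=|S|^2-(\tr S)^2-(1+2c)S(X,X)+(1-c)(\tr S)|X|^2+2c|X|^4 .
$$
Note that $J_c(t^2S,tX)=t^4J_c(S,X)$. This polynomial arises from the following identity.

\begin{lem}\label{divergence}
Let $w$ be a positive smooth function on a Riemannian manifold. Put $S=\nabla^2w/w$, $X=\nabla w/w$ and
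$$
Z=\frac{\nabla_{\nabla w}\nabla w-\Delta w\,\nabla w}{w}-c\,\frac{|\nabla w|^2\nabla w}{w^2}.
$$
Then $\dv Z=w\big(Rc(X,X)+J_c(S,X)\big)$.
\end{lem}

\begin{proof}
By (\ref{bochner}), the divergence of the first fraction is
$$
w\big(|S|^2-(\tr S)^2+Rc(X,X)-S(X,X)+(\tr S)|X|^2\big).
$$
The divergence of the second fraction is
$$
w\big(2S(X,X)+(\tr S)|X|^2-2|X|^4\big).
$$
Subtracting $c$ times the second expression from the first proves the lemma.
\end{proof}

\begin{defn}\label{admissible}
A pinching set is \emph{admissible} if there is $c>0$ such that $J_c(S,X)>0$ whenever $F(S)=0$ and $(S,X)\neq(0,0)$.
\end{defn}

We check admissibility by means of the next inequality.

\begin{lem}\label{algebra}
Let $H>3$ and $c=\frac{H}{2(H-3)}$. Suppose that $\tr S=-2$ and $S\leq(h-2)I$ for a real number $h$. Then for every $X$,
\begin{equation}\label{Jbound}
J_c(S,X)\geq|S|^2-(h-2)^2-h-\frac{9(h-H)^2}{4H(H-3)} .
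\end{equation}
\end{lem}

\begin{proof}
Put $x=|X|^2$. Using $S(X,X)\leq(h-2)x$ and then minimizing over $x\in\mathbb{R}$, we have
\begin{align*}
J_c(S,X)&\geq|S|^2-4-\big(h+2c(h-3)\big)x+2cx^2\\
&\geq|S|^2-4-\frac{\big(h+2c(h-3)\big)^2}{8c}\\
&=|S|^2-4-h(h-3)-\frac{\big(h-2c(h-3)\big)^2}{8c}.
\end{align*}
Now use $4+h(h-3)=(h-2)^2+h$ and $h-2c(h-3)=\frac{3(H-h)}{H-3}$.
\end{proof}

Since $J_c(0,X)=2c|X|^4$, only matrices $S\neq0$ need to be considered in Definition \ref{admissible}. In the next two proofs we will see that $F(S)=0$ and $S\neq0$ imply $\tr S<0$. By homogeneity we may then assume $\tr S=-2$.

\begin{lem}\label{ball}
If $n\geq4$ and $\frac1n<\sigma<\frac1{n-1}$, then
$$
\cP=\{\rho:\ \tr\rho=1,\ |\rho|^2\leq\sigma\}
$$
is an admissible pinching set.
\end{lem}

\begin{proof}
Write $\sigma-\frac1n=\frac{\tau^2}{n(n-1)}$ with $0<\tau<1$. Then $\cP$ consists of the matrices of trace one with $|\rho^\circ|^2\leq\frac{\tau^2}{n(n-1)}$. By (\ref{eig}) they satisfy $\rho\geq\frac{1-\tau}{n}I$. Since $n\geq4$, they also satisfy (\ref{cordes}). So $\cP$ is a pinching set, and
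$$
F(S)=\tr S+\frac{2\tau}{n-2}\sqrt{\frac{n}{n-1}}\,|S^\circ| .
$$
If $F(S)=0$ and $S\neq0$, then $\tr S<0$, and we normalize $\tr S=-2$. Put
$$
Y=\frac{n-2}{\tau},\qquad H=\frac{n-1}{n}(Y+2)>n-1\geq3 .
$$
Then $|S^\circ|^2=\frac{n-1}{n}Y^2$. By (\ref{eig}), the largest eigenvalue of $S$ is at most $\frac{n-1}{n}Y-\frac2n=H-2$. Also
$$
|S|^2=\frac4n+\frac{n-1}{n}Y^2=(H-2)^2+\frac{H^2}{n-1}.
$$
The number $H$ does not depend on $S$. Lemma \ref{algebra} with $h=H$ gives
$$
J_c(S,X)\geq\frac{H^2}{n-1}-H>0 ,
$$
as required.
\end{proof}

\begin{lem}\label{simplex}
If $n\geq3$, and $\epsilon>\epsilon_n$ is sufficiently close to $\epsilon_n$, then
$$
\cP=\{\rho:\ \tr\rho=1,\ \rho\geq\epsilon I\}
$$
is an admissible pinching set.
\end{lem}

\begin{proof}
We have $\frac{1}{2(n-1)}\leq\epsilon_n<\frac1n$, and we assume $\epsilon<\frac1n$. The elements of $\cP$ are the matrices $\rho=\epsilon I+(1-n\epsilon)\rho_1$ with $\rho_1\geq0$ and $\tr\rho_1=1$. They satisfy
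$$
|\rho^\circ|^2\leq(1-n\epsilon)^2\,\frac{n-1}{n}.
$$
Since $1-n\epsilon<\frac{n-2}{2(n-1)}$, this implies (\ref{cordes}). So $\cP$ is a pinching set, and
$$
\frac{n-2}{2n}F(S)=\Big(\frac12-\epsilon\Big)\tr S-(1-n\epsilon)\lambda_{\min}(S).
$$

Let $F(S)=0$ and $S\neq0$. By (\ref{N}) we have $\tr S\leq0$. If $\tr S=0$, then $\lambda_{\min}(S)=0$ and hence $S=0$. So we may normalize $\tr S=-2$, and then
$$
\lambda_{\min}(S)=-p,\qquad p:=\frac{1-2\epsilon}{1-n\epsilon}.
$$
The number $p$ is strictly increasing in $\epsilon$. Its value at $\epsilon=\epsilon_n$ is $2$ if $n\leq10$, and $\frac12(1+\sqrt{n-1})$ if $n\geq10$.

Put $h=\lambda_{\max}(S)+2$. Since all eigenvalues are at least $-p$, we have $h\leq(n-1)p$. The $n-2$ eigenvalues other than the smallest and the largest have sum $p-h$. Hence for every $H>3$, with $c$ as in Lemma \ref{algebra},
\begin{equation}\label{Jp}
J_c(S,X)\geq p^2+\frac{(h-p)^2}{n-2}-h-\frac{9(h-H)^2}{4H(H-3)} .
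\end{equation}

Suppose first that $n\leq9$. For $\epsilon$ close to $\epsilon_n$ we have $2<p<\frac{18}{7}$. Take $H=6$. Using $n-2\leq8$ and $h\leq8p$, we get
\begin{align*}
J_c(S,X)&\geq p^2+\frac{(h-p)^2}{8}-h-\frac{(h-6)^2}{8}\\
&=\frac{(p-2)(9p+18-2h)}{8}\geq\frac{(p-2)(18-7p)}{8}>0 .
\end{align*}

Suppose now that $n\geq10$. Take $H=p+\frac{n-2}{2}$. Then the right side of (\ref{Jp}) equals
$$
\Big(p-\frac12\Big)^2-\frac{n-1}{4}+\Big(\frac1{n-2}-\frac{9}{4H(H-3)}\Big)(h-H)^2 .
$$
Here $(p-\frac12)^2>\frac{n-1}{4}$ because $\epsilon>\epsilon_n$. Since $p>2$, we have
$$
4H(H-3)\geq(n+2)(n-4)=9(n-2)+(n-1)(n-10)\geq9(n-2).
$$
So the coefficient of $(h-H)^2$ is nonnegative, and again $J_c(S,X)>0$.
\end{proof}

We can now prove the weighted Bochner inequality. The integrals in it converge absolutely, since $|Rc(\nabla v,\nabla v)|\leq Q(\nabla v,\nabla v)+|Tv|^2$ and $|F(S)|\leq C|S|$.

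\begin{thm}\label{weighted}
Assume \textup{(H)} with $\cP$ admissible. There is a constant $C_0$, depending only on $\cP$, such that for every nonnegative function $v\in\cH$ and every $s>0$,
\begin{equation}\label{weightedineq}
\int\frac{Rc(\nabla v,\nabla v)}{v+s}\leq C_0\int\frac{F(\nabla^2v)^2}{v+s}.
\end{equation}
\end{thm}

\begin{proof}
Let $c$ be as in Definition \ref{admissible}. On the compact set where $|S|^2+|X|^4=1$ and $J_c(S,X)\leq0$, the function $F(S)$ has no zero. By compactness and homogeneity, there are $C_0,\delta>0$ such that
\begin{equation}\label{coercive}
J_c(S,X)+C_0F(S)^2\geq\delta\big(|S|^2+|X|^4\big)\qquad\text{for all }S,X .
\end{equation}

\emph{Step 1: a local inequality.} Suppose that $v$ is smooth, and apply Lemma \ref{divergence} to $w=v+s$. We have $|Z|\leq Cw|X|(|S|^2+|X|^4)^{1/2}$. So for any compactly supported Lipschitz function $\eta$,
\begin{align*}
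\int\eta^2w\big(Rc(X,X)+J_c(S,X)\big)&=-2\int\eta\langle\nabla\eta,Z\rangle\\
&\leq\delta\int\eta^2w\big(|S|^2+|X|^4\big)\\
&\quad+C_1\int|\nabla\eta|^2w|X|^2 ,
\end{align*}
where $C_1$ depends only on $\cP$. Together with (\ref{coercive}), this gives
\begin{equation}\label{localineq}
\int\eta^2\,\frac{Rc(\nabla v,\nabla v)}{v+s}\leq C_0\int\eta^2\,\frac{F(\nabla^2v)^2}{v+s}+\frac{C_1}{s}\int|\nabla\eta|^2|\nabla v|^2 .
\end{equation}

\emph{Step 2: the cutoff functions.} We still assume that $v$ is smooth. Let $\{\phi_i\}$ be a partition of unity subordinate to a locally finite cover by relatively compact coordinate charts. Choose numbers $\alpha_i>0$ with $\sum\alpha_i\|\nabla\phi_i\|_{L^2}<\infty$. Since $v\in\cH$, there are $v_j\in C_c^\infty(M)$ with $\|v-v_j\|\to0$. By (\ref{local}), we may assume that $\nabla v_j\to\nabla v$ almost everywhere. Define
$$
q=|\nabla v|+\sum_i\alpha_i\phi_i,\qquad q_j=|\nabla(v-v_j)|+\sum_{i>j}\alpha_i\phi_i .
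$$
These functions are locally Lipschitz, $q>0$, each $q_j$ equals $q$ outside a compact set, and $q_j\to0$ almost everywhere. By Kato's inequality, $\nabla q\in L^2$ and $\|\nabla q_j\|_{L^2}\to0$. Put
$$
\eta_j=\max\{1-q_j/q,\,0\}.
$$
Then $\eta_j$ is Lipschitz with compact support, $0\leq\eta_j\leq1$, and $\eta_j\to1$ almost everywhere. Moreover,
$$
|\nabla v||\nabla\eta_j|\leq q|\nabla\eta_j|\leq|\nabla q_j|+\min\{1,q_j/q\}\,|\nabla q| ,
$$
and the right side tends to zero in $L^2$ by dominated convergence. Taking $\eta=\eta_j$ in (\ref{localineq}) and letting $j\to\infty$ proves (\ref{weightedineq}) for smooth $v$.

\emph{Step 3: approximation.} Let $v\in\cH$ be any nonnegative function, and let $k\geq1$. By mollifying $\phi_iv$ in its chart, we find a nonnegative smooth function $v_{i,k}$, compactly supported in the same chart, such that
$$
\|v_{i,k}-\phi_iv\|+\|v_{i,k}-\phi_iv\|_{L^2}\leq2^{-i-k}.
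$$
Each difference $v_{i,k}-\phi_iv$ is a compactly supported $W^{2,2}$ function, so it belongs to $\cH$. Hence $v^{(k)}=\sum_iv_{i,k}$ is a nonnegative smooth function in $\cH$, we have $\|v^{(k)}-v\|\to0$, and $v^{(k)}\to v$ almost everywhere. In the inequality (\ref{weightedineq}) for $v^{(k)}$, the numerators converge in $L^1$, while the weights $1/(v^{(k)}+s)$ are bounded by $1/s$ and converge almost everywhere. So the inequality passes to the limit.
\end{proof}

\section{Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}}

All three theorems follow from one statement.

\begin{thm}\label{general}
Let $\cP$ be an admissible pinching set, let $(M^n,g)$ be complete, and let $K\subset M$ be compact. If $g$ is $\cP$-pinched and $R\geq0$ on $M\setminus K$, then $Rc\equiv0$ on every unbounded component of $M\setminus K$.
\end{thm}

\begin{proof}
Suppose that $Rc\not\equiv0$ on an unbounded component $\Omega$. By Lemma \ref{unique}, $R>0$ almost everywhere on $\Omega$.

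We first discard the other components. Let $D$ be a nonempty compact domain with smooth boundary whose interior contains $K$. The set $M\setminus D$ has finitely many components, so $\Omega$ contains an unbounded one, say $\Omega'$. Double $\overline{\Omega'}$ along its compact boundary. Give the double a smooth metric which agrees with $g$ on both copies outside a compact neighborhood of that boundary. The resulting manifold is connected, complete and noncompact, and it satisfies (H) for a suitable compact set. Thus we may assume that $(M,g)$ and $K$ satisfy (H).

Let $u$ and $K_1$ be given by Lemma \ref{existence}, with $u$ normalized as in Theorem \ref{flux}. Then $u>0$ almost everywhere, and the essential infimum $\mu$ of $u$ on $K_1$ is positive. We apply Theorem \ref{weighted} to $u$. Since $F(\nabla^2u)=0$ outside $K_1$, for every $s>0$ we get
$$
\int_{M\setminus K_1}\frac{Rc(\nabla u,\nabla u)}{u+s}\leq\frac1\mu\int_{K_1}\Big(C_0F(\nabla^2u)^2+|Rc|\,|\nabla u|^2\Big).
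$$
The right side is finite, because $u\in W^{2,2}_{loc}$, and it does not depend on $s$. The integrand on the left is nonnegative. Letting $s\to0$, we obtain by monotone convergence
$$
\int_{M\setminus K_1}\frac{Rc(\nabla u,\nabla u)}{u}<\infty .
$$
This contradicts (\ref{infinite}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}]
Assume that $R\geq0$ and that one of the two pinching conditions holds outside $K$. The hypotheses remain valid if we increase $\sigma$ within $\sigma<\frac1{n-1}$, or decrease $\epsilon$ within $\epsilon>\epsilon_n$. So we may assume that Lemma \ref{ball} or Lemma \ref{simplex} applies. Let $\cP$ be the corresponding admissible pinching set. At a point of $M\setminus K$ with $R>0$ we have $Rc/R\in\cP$. At a point with $R=0$, either condition gives $Rc=0$. Hence $g$ is $\cP$-pinched on $M\setminus K$, and Theorem \ref{general} gives Theorem \ref{main3}.

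If $M$ is noncompact, then $M\setminus K$ has an unbounded component, namely the one containing the tail of a ray. The scalar curvature vanishes on that component, so it cannot be positive everywhere outside $K$. This proves Theorems \ref{main1} and \ref{main2}.
\end{proof}

We end with the examples showing that the constants are sharp. If $g_k$ is a metric of constant sectional curvature $k$ in dimension $n-1$, the Ricci eigenvalues of $dt^2+f(t)^2g_k$ are
$$
\lambda_0=-(n-1)\frac{f''}{f},\qquad\lambda_1=-\frac{f''}{f}+(n-2)\frac{k-f'^2}{f^2},
$$
with multiplicities $1$ and $n-1$.

\begin{rem}\label{ex1}
The cylinder shows that $\sigma=\frac1{n-1}$ is not allowed in Theorem \ref{main1}. Even the strict inequality $|Rc|^2<\frac1{n-1}R^2$ at every point is not enough. Indeed, $k=1$ and $f=\tanh t$ define a complete metric on $\mathbb{R}^n$ with
$$
0<\lambda_0=2(n-1)\sech^2t\leq\lambda_1=n-2+n\sech^2t ,
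$$
and therefore
$$
R^2-(n-1)|Rc|^2=\lambda_0\big(2(n-1)\lambda_1-(n-2)\lambda_0\big)>0 .
$$
\end{rem}

\begin{rem}\label{ex2}
On $\mathbb{R}\times T^{n-1}$ take $k=0$ and a positive smooth function $f$ equal to $\log|t|$ for $|t|\geq3$. The metric is complete, and for $|t|\geq3$ we have
$$
\lambda_0=\frac{n-1}{t^2\log|t|},\qquad\lambda_1=\frac{1}{t^2\log|t|}\Big(1-\frac{n-2}{\log|t|}\Big).
$$
So $Rc>0$ near infinity, $\lambda_1<\lambda_0$, and $\lambda_1/R\to\frac1{2(n-1)}$. For every $0<\epsilon<\frac1{2(n-1)}$, this metric satisfies $Rc\geq\epsilon Rg>0$ outside a compact set. Hence the constant in Theorem \ref{main2} is optimal for $3\leq n\leq10$. For $n\geq11$ the optimal constant lies between $\frac1{2(n-1)}$ and $\epsilon_n$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BMOP} L.~Benatti, C.~Mantegazza, F.~Oronzio and A.~Pluda, \emph{A note on Ricci-pinched three-manifolds}, arXiv:2409.05078.

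\bibitem{BS} S.~Brendle and R.~Schoen, \emph{Sphere theorems in geometry}, Surveys in Differential Geometry XIII, International Press, 2009, 49--84.

\bibitem{CZ} B.-L.~Chen and X.-P.~Zhu, \emph{Complete Riemannian manifolds with pointwise pinched curvature}, Invent. Math. 140 (2000), 423--452.

\bibitem{Cheng} L.~Cheng, \emph{On locally conformally flat manifolds with positive pinched Ricci curvature}, arXiv:2303.06648.

\bibitem{CY} S.-Y.~Cheng and S.-T.~Yau, \emph{Hypersurfaces with constant scalar curvature}, Math. Ann. 225 (1977), 195--204.

\bibitem{CLN} B.~Chow, P.~Lu and L.~Ni, \emph{Hamilton's Ricci flow}, Graduate Studies in Mathematics 77, American Mathematical Society, 2006.

\bibitem{Cordes} H.~O.~Cordes, \emph{\"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen}, Math. Ann. 131 (1956), 278--312.

\bibitem{DT} C.~De Lellis and P.~M.~Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations 43 (2012), 347--354.

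\bibitem{DJ} Y.~Deng and R.~Ji, \emph{Complete K\"ahler manifolds with pinched Ricci curvature}, arXiv:2610.40419.

\bibitem{DLSST} A.~Deruelle, M.-C.~Lee, F.~Schulze, M.~Simon and P.~M.~Topping, \emph{PIC1 pinched manifolds are flat or compact}, arXiv:2603.22086.

\bibitem{DSS} A.~Deruelle, F.~Schulze and M.~Simon, \emph{Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds}, arXiv:2203.15313.

\bibitem{GLZ} M.~Gao, Y.~Liu and G.~Zhang, \emph{Curvature sign rigidity and sharp pointwise pinching thresholds}, arXiv:2609.07252.

\bibitem{GS} B.~Gidas and J.~Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981), 525--598.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gu} H.-L.~Gu, \emph{Manifolds with pointwise Ricci pinched curvature}, arXiv:0707.0034.

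\bibitem{LT} M.-C.~Lee and P.~M.~Topping, \emph{Three-manifolds with non-negatively pinched Ricci curvature}, arXiv:2204.00504.

\bibitem{LN} G.~Liu and L.~Ni, \emph{Ricci pinching on complete K\"ahler manifolds}, arXiv:2610.16563.

\bibitem{Lott} J.~Lott, \emph{On 3-manifolds with pointwise pinched nonnegative Ricci curvature}, Math. Ann. 388 (2024), 2787--2806.

\bibitem{MC} L.~Ma and L.~Cheng, \emph{Yamabe flow and Myers type theorem on complete manifolds}, J. Geom. Anal. 24 (2014), 246--270.

\bibitem{N05} L.~Ni, \emph{Ancient solutions to K\"ahler-Ricci flow}, Math. Res. Lett. 12 (2005), 633--654.

\bibitem{N25} L.~Ni, \emph{Is a complete Riemannian manifold with positively pinched Ricci curvature compact}, arXiv:2510.10279.

\bibitem{NW} L.~Ni and B.~Wu, \emph{Complete manifolds with nonnegative curvature operator}, Proc. Amer. Math. Soc. 135 (2007), 3021--3028.

\bibitem{SS} I.~Smears and E.~S\"uli, \emph{Discontinuous Galerkin finite element approximation of Hamilton--Jacobi--Bellman equations with Cordes coefficients}, SIAM J. Numer. Anal. 52 (2014), 993--1016.

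\bibitem{Yin} H.~Yin, \emph{Ricci pinching on complete K\"ahler manifolds with nonnegative bisectional curvature}, arXiv:2610.22969.

\end{thebibliography}

\end{document}
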